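\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\dl}{\delta}
\newcommand{\ld}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\dx}{\partial_x}
\newcommand{\dt}{\partial_t}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[Mixing of Hamiltonian flows]{Modulation spaces, white noise, and mixing of Hamiltonian flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove mixing for two classes of Hamiltonian systems in infinite volume, without using integrability or weak coupling. The first consists of the Galilean invariant quadratic Schr\"odinger systems on the line, such as the equations of second harmonic generation. Working in weighted modulation spaces, we show that smooth solutions with regularized white noise data converge almost surely, globally in time, to a flow that preserves white noise. This flow is mixing of all orders, its spectrum is absolutely continuous, and correlations of polynomial observables are $O(|t|^{-1/2})$. The second class consists of the one-dimensional classical gases with a smooth, superstable pair potential of finite range. We show that their Gibbs dynamics is mixing at every temperature and activity.
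\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The statistical study of nonlinear dispersive equations goes back to Lebowitz, Rose, and Speer \cite{LRS}, who constructed Gibbs measures for the nonlinear Schr\"odinger equation (NLS), and to Bourgain \cite{B94,B00}, who proved invariance on the circle and on the line. A typical field under such a measure resembles a Brownian path or its derivative, so the equation must be solved at very low regularity. B\'enyi and Oh \cite{BO} located these random fields in the scale of modulation spaces, and proposed these spaces as common ground for time-frequency analysis, probability, and PDEs. Invariance is now known in many difficult cases. We mention Gibbs measures in dimensions two and three \cite{DNY,BDNY} and on the line \cite{BS}, and white noise for KdV \cite{QV,Oh,KMV} and for the fourth order NLS \cite{OTW}. White noise data for the cubic NLS on the circle were treated recently in \cite{NLSwn}.

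Statistical mechanics asks for more than invariance. Time averages should equal ensemble averages, and a perturbed equilibrium should relax. In other words, the flow should be ergodic and mixing. McKean and Vaninsky conjectured ergodicity for nonlinear wave equations on the line, and McKean \cite{McK} proved it for the sinh-Gordon equation. Very recently, the white noise KdV flow on the line was shown to be mixing \cite{KdVmix}. Both equations are completely integrable. The older theory of infinite particle systems is in a similar state. Mixing is known for the ideal gas \cite{VS}, hard rods \cite{Si,AGL}, and harmonic crystals \cite{LL}; see the survey \cite{DSS}. It is also known when finitely many nonlinear degrees of freedom are coupled to a linear field \cite{JP}. Soft arguments give ergodicity along almost every ray in space-time, as in \cite{AD}, but not along a prescribed one. We know of no earlier proof that an equilibrium state at rest is mixing for a translation invariant Hamiltonian PDE, or a classical gas, that is neither linear nor integrable.

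In this article we give such proofs for two classes of systems. The model case of the first class is
\begin{equation}\label{SHG}
i\dt u_1+\tfrac12\dx^2u_1=\overline{u_1}u_2,\qquad
i\dt u_2+\tfrac14\dx^2u_2=\beta u_2+\tfrac12u_1^2,\qquad x\in\R .
\end{equation}
This is the standard model of second harmonic generation, and it is generally regarded as non-integrable \cite{BDST}; see \cite{HOT} for its Cauchy problem. In Theorem \ref{THM:flow} we construct its global flow for white noise data, as a limit of smooth solutions, and prove invariance. In Theorem \ref{THM:mix} we show that this flow is mixing of all orders, with a rate. The second class is Newton's equations for infinitely many particles on the line. Theorem \ref{THM:gas} states that their Gibbs dynamics is mixing.

Both mixing theorems rest on one observation. A Galilean boost by a small velocity $q$ hardly changes a local observable at time $0$, but it moves the configuration at time $t$ by $qt$. If the boost does not change the measure, we may average over $q$, and decay of correlations in space turns into decay in time. For a boost invariant state this idea is due to Narnhofer and Thirring \cite{NT}, who applied it to the tracial state of fermions whose interaction is cut off in the relative momentum. A similar shearing underlies Marcus's work on horocycle flows \cite{Mar}. White noise is boost invariant, so the main task for \eqref{SHG} is to build a flow that respects the symmetry. Modulation spaces suit this task because boosts and translations act on them isometrically. The passage to infinite volume follows the scheme of \cite{B00}.

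A Gibbs measure at finite temperature is singular with respect to its boosts, and here a further idea is needed. We boost only the particles that can influence the origin by time $t$. There are about $t$ of them, so a boost of size $q\ll t^{-1/2}$ is statistically invisible, while the displacement $qt$ is still large. The use of a localized symmetry of small entropy is in the spirit of Mermin--Wagner arguments such as \cite{FP}.

We do not prove the conjecture of McKean and Vaninsky, nor mixing for the Gibbs measure of NLS; see Remark \ref{REM:limits}.

\subsection{Modulation spaces}

Fix masses $m_1,\dots,m_A>0$. A field is a vector $f=(f_1,\dots,f_A)$ of complex tempered distributions on $\R$, and we put $f_{-a}=\overline{f_a}$ and $m_{-a}=-m_a$. We write $z=(x,p)$ for a position and a velocity. With $g(y)=\pi^{-1/4}e^{-y^2/2}$, the wave packets and the short-time Fourier transform are
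\[
g^a_z(y)=e^{im_ap(y-x)}g(y-x),\qquad V_af(z)=\jb{f_a,g^a_z}.
\]
We have the inversion formula \cite{Gr}
\begin{equation}\label{inv}
f_a=\frac{|m_a|}{2\pi}\int_{\R^2}V_af(z)\,g^a_z\,dz .
\end{equation}
For $0\le\dl\le1$, the weighted modulation space $M_\dl$ has the norm
\[
\|f\|_{M_\dl}=\sup_{a,z}\,\jb{z}^{-\dl}|V_af(z)|,\qquad \jb{z}=(1+|z|^2)^{1/2}.
\]
Thus $M:=M_0$ is $M^{\infty,\infty}$. We use translations, boosts, phase rotations, and dilations:
\[
\tau_yf=f(\cdot-y),\quad (\Gamma_qf)_a=e^{im_aqx}f_a,\quad (\rho_\vartheta f)_a=e^{im_a\vartheta}f_a,\quad S_\ld f=\ld^2f(\ld\,\cdot).
\]
The first three are isometries of $M$ and are bounded on $M_\dl$. By \eqref{inv}, $S_\ld$ has norm $\lesssim\max(\ld,\ld^{-1})^C$ on $M_\dl$. The Schr\"odinger group is bounded on $M_\dl$, locally uniformly in time; see \cite{BGOR} or \eqref{packet} below.

A \emph{cutoff} is a real function $\theta\in C_c^\infty(\R)$ equal to $1$ near the origin. For $N\ge1$ we set $(\theta_Nf)_a=\theta(D/(m_aN))f_a$, where $D=-i\dx$. The function $N(\theta_N-\theta(p/N))g_z^a$ is a wave packet at $z$ whose profile is bounded in the Schwartz space. Hence
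\begin{equation}\label{mult}
V_a(\theta_Nf)(z)=\theta(p/N)V_af(z)+\frac1N\int k(z,z')V_af(z')\,dz',
\end{equation}
with $|k(z,z')|\lesssim\jb{z-z'}^{-4}$. In particular, $\theta_N$ is uniformly bounded on $M_\dl$, and
\begin{equation}\label{tail}
\|(1-\theta_N)f\|_{M_{\dl+\dl'}}\lesssim N^{-\dl'}\|f\|_{M_\dl}.
\end{equation}

\subsection{White noise}

Let $\xi_1,\dots,\xi_A$ be independent complex white noises on $\R$ with $\E|\jb{\xi_a,h}|^2=m_a^{-1}\|h\|_{L^2}^2$, and let $\mu$ be the law of $\xi$. Its formal density is $e^{-\mathcal M}$, where
\[
\mathcal M(u)=\sum_am_a\int|u_a|^2\,dx
\]
is the mass. The maps $\tau_y$, $\Gamma_q$, and $\rho_\vartheta$ preserve $\mu$. We write $\xi^N$ for the $N$-periodic extension of the restriction of $\xi$ to $[-N/2,N/2)$.

\begin{lemma}\label{LEM:gauss}
Let $f$ be a centered Gaussian field, $\sigma(z)^2=\max_a\E|V_af(z)|^2$, and $r\ge2$. Then
\[
\big(\E\|f\|_{M_\dl}^r\big)^{1/r}\lesssim\sqrt r\,\big\|\jb{z}^{-\dl}\sigma\big\|_{L^r(\R^2)},
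\]
uniformly in $r$. If $\dl=0$ and $f$ has period $\ell\ge1$, one may replace $\R^2$ by $[0,\ell]\times\R$.
\end{lemma}

\begin{proof}
By \eqref{inv}, $|V_af(z)|\lesssim\int e^{-c|z-z'|^2}|V_af(z')|\,dz'$. By H\"older's inequality, $\|f\|_{M_\dl}\lesssim\sum_a\|\jb{z}^{-\dl}V_af\|_{L^r}$. In the periodic case $V_af$ is periodic in $x$, and one period suffices. Now take Gaussian moments.
\end{proof}

In particular, $\xi\in M_\dl$ almost surely for every $\dl>0$.

\section{White noise dynamics}

\subsection{Quadratic Schr\"odinger systems}

We consider the Hamiltonian system
\begin{equation}\label{NLS}
i\dt u_a+\frac1{2m_a}\dx^2u_a=\beta_au_a+\frac{\partial\mathcal P}{\partial\overline{u_a}}(u),\qquad
\mathcal P(u)=\operatorname{Re}\sum_{m_a+m_b=m_c}\gamma_{abc}\,u_au_b\overline{u_c},
\end{equation}
where $a,b,c\in\{1,\dots,A\}$, and $\beta_a\in\R$ and $\gamma_{abc}\in\mathbb C$ are arbitrary. Since the couplings are arbitrary, the normalization of $\mu$ is no restriction. The choice $(m_1,m_2)=(1,2)$ and $\mathcal P=\operatorname{Re}(u_1^2\overline{u_2})$ gives \eqref{SHG}.

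We abbreviate \eqref{NLS} as $\dt u=Lu+B(u,u)$. Here $L$ is diagonal, and $B(u,v)_a$ is a linear combination of monomials $u_bv_c$ with $b,c\in\{\pm1,\dots,\pm A\}$ and $m_b+m_c=m_a$. The mass is conserved. If $u$ is a solution, then so is
\begin{equation}\label{gal}
\rho_{-q^2t/2}\,\Gamma_q\,\tau_{qt}\,u(t).
\end{equation}
Moreover, $S_\ld u(\ld^2t)$ solves \eqref{NLS} with $\ld^2\beta_a$ in place of $\beta_a$. All our estimates are uniform for bounded $\beta_a$, so we do not mention this change again.

By a \emph{smooth solution} we mean a global solution whose derivatives are all bounded on each strip $[-T,T]\times\R$. Solutions with bounded derivatives are determined by their data, by Gronwall's inequality in the algebra $M^{\infty,1}$; see \cite{BOk}. Smooth periodic data give smooth solutions, by the $L^4$ Strichartz estimate \cite{B93}, conservation of mass, and persistence of regularity.

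\begin{theorem}\label{THM:flow}
Let $0<\dl\le\frac1{20}$. There exist a set $\Sigma\subset M_\dl$ of full $\mu$-measure and a group $(\Phi_t)_{t\in\R}$ of bijections of $\Sigma$ with the following properties.
\begin{itemize}
\item[(a)] For $u_0\in\Sigma$, the function $u(t)=\Phi_tu_0$ belongs to $C(\R;M_\dl)$ and solves \eqref{NLS}: for every cutoff $\theta$,
\[
\dt u-Lu=\lim_{K\to\infty}B(\theta_Ku,\theta_Ku)\quad\text{in }\mathcal D'(\R^2).
\]
\item[(b)] Let $\theta$ be a cutoff, and let $u^N$ be the smooth solution of \eqref{NLS} with data $\theta_N\xi^N$. Almost surely, $u^N(t)\to\Phi_t\xi$ in $M_\dl$, locally uniformly in $t$, as $N\to\infty$ through powers of $2$.
\item[(c)] Each $\Phi_t$ preserves $\mu$.
\item[(d)] The maps $\tau_y$, $\Gamma_q$, $\rho_\vartheta$ preserve $\Sigma$. The flow commutes with $\tau_y$ and $\rho_\vartheta$, and $\Phi_t\Gamma_q=\rho_{-q^2t/2}\Gamma_q\tau_{qt}\Phi_t$.
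\end{itemize}
\end{theorem}

By a \emph{polynomial} we mean a polynomial in finitely many variables $\jb{u_{\pm a},h}$ with $h\in C_c^\infty(\R)$. Polynomials are dense in $L^r(\mu)$ for $r<\infty$.

\begin{theorem}\label{THM:mix}
The flow $\Phi_t$ has the following properties.
\begin{itemize}
\item[(a)] The unitary group $F\mapsto F\circ\Phi_t$ has purely absolutely continuous spectrum on the orthogonal complement of the constants in $L^2(\mu)$.
\item[(b)] For polynomials $F$ and $G$,
\[
\Big|\int(F\circ\Phi_t)\,G\,d\mu-\int F\,d\mu\int G\,d\mu\Big|\le C_{F,G}\jb{t}^{-1/2}.
\]
\item[(c)] For $F_0,\dots,F_n\in L^\infty(\mu)$,
\[
\int\prod_{i=0}^nF_i\circ\Phi_{t_i}\,d\mu\longrightarrow\prod_{i=0}^n\int F_i\,d\mu\qquad\text{as }\min_{i\ne j}|t_i-t_j|\to\infty .
\]
\end{itemize}
\end{theorem}

The ergodic theorem and the Cameron--Martin theorem then give the following.

\begin{corollary}
For $F\in L^1(\mu)$, we have $\frac1T\int_0^TF(\Phi_t\xi)\,dt\to\int F\,d\mu$ almost surely. If the law of $u_0$ is absolutely continuous with respect to $\mu$, then $\E F(\Phi_tu_0)\to\int F\,d\mu$ as $|t|\to\infty$ for every bounded measurable $F$. This applies to $u_0=\xi+f$ for any $f\in L^2(\R)$.
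\end{corollary}

\begin{remark}
No renormalization is needed in Theorem \ref{THM:flow}. The flow does not depend on $\theta$, nor on the choice of approximating solutions within the class introduced in Subsection \ref{SUB:flow}. We do not claim uniqueness among all distributional solutions.
\end{remark}

\begin{remark}
The constant in Theorem \ref{THM:mix}\,(b) does not depend on $\beta_a$ or $\gamma_{abc}$. The exponent $\frac12$ is attained by linear observables when $\mathcal P=0$.
\end{remark}

We prove Theorem \ref{THM:flow} in the rest of this section, and Theorem \ref{THM:mix} in Section \ref{SEC:mix}.

\subsection{Local theory in modulation spaces}

Two wave packets with relative velocity $p$ interact at a time frequency of order $p^2$, with an uncertainty of order $|p|$. We therefore decompose the time frequency into intervals of this shape, as in the $\alpha$-modulation spaces of Gr\"obner \cite{Grb} with $\alpha=\frac12$.

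Let $\omega_n=n|n|$ for $n\in\Z$. Choose a smooth partition of unity $\sum_n\psi_n=1$ with $\operatorname{supp}\psi_n\subset[\omega_{n-1},\omega_{n+1}]$, $\psi_{-n}(\omega)=\psi_n(-\omega)$, and $|\psi_n^{(k)}|\lesssim_k\jb{n}^{-k}$. Put $Q_n=\psi_n(-i\dt)$ and
\[
\|F\|_{s,\dl}=\sum_{n\in\Z}\jb{n}^s\sup_{t,z}\,\jb{z}^{-\dl}|Q_nF(t,z)|,\qquad
\|u\|_{X_\dl}=\max_a\big\|V_a(e^{-tL}u(t))\big\|_{\frac34,\dl}.
\]
Then $X_\dl$ is a Banach space, and $\sup_{|t|\le1}\|u(t)\|_{M_\dl}\lesssim\|u\|_{X_\dl}$. The kernel in \eqref{mult} does not depend on $t$, and $\theta_N$ commutes with $L$. So \eqref{mult} and \eqref{tail} carry over to $X_\dl$.

Fix $\eta\in C_c^\infty((-2,2))$ with $\eta=1$ on $[-1,1]$. Then $\|\eta e^{tL}f\|_{X_\dl}\lesssim\|f\|_{M_\dl}$. Define
\[
\I(u,v)(t)=\eta(t)\int_0^te^{(t-t')L}\eta(t')B(u,v)(t')\,dt' .
\]
The proof of the next proposition is deferred to Appendix \ref{APP}.

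\begin{proposition}\label{PROP:bil}
Let $0\le\dl_1,\dl_2\le\frac1{20}$. Then $\I$, understood as the limit of $\I(\theta_Nu,\theta_Nv)$, satisfies
\begin{equation}\label{bil}
\|\I(u,v)\|_{X_{\dl_1+\dl_2}}\lesssim\|u\|_{X_{\dl_1}}\|v\|_{X_{\dl_2}}.
\end{equation}
Moreover, for every cutoff $\theta$,
\begin{equation}\label{comm}
\|\I(\theta_Nu,v)-\theta_N\I(u,v)\|_{X_0}\lesssim N^{-\frac1{20}}\|u\|_{X_0}\|v\|_{X_0},
\end{equation}
and likewise in the second argument. These bounds hold for each monomial of $B$ separately.
\end{proposition}

\begin{lemma}\label{LEM:local}
There is $c_0>0$ such that a smooth solution with $\|u(0)\|_M\le c_0$ agrees on $[-1,1]$ with a solution of
\begin{equation}\label{fix}
u=\eta e^{tL}u(0)+\I(u,u),\qquad \|u\|_{X_0}\lesssim\|u(0)\|_M .
\end{equation}
For two such solutions,
\begin{equation}\label{lip}
\sup_{|t|\le1}\|u(t)-u'(t)\|_{M_\dl}\le C\|u(0)-u'(0)\|_{M_\dl}.
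\end{equation}
\end{lemma}

\begin{proof}
By \eqref{bil}, equation \eqref{fix} is solved by contraction in $X_0$, and the fixed point depends smoothly on the data in $M$. The map $y\mapsto\tau_yu(0)$ is smooth in $M$, and \eqref{fix} is translation invariant. Hence all $x$-derivatives of the fixed point lie in $X_0$, and so they are bounded for $|t|\le1$. By uniqueness, the fixed point agrees with the given solution there. Finally, \eqref{bil} gives
\[
\|u-u'\|_{X_\dl}\lesssim\|u(0)-u'(0)\|_{M_\dl}+c_0\|u-u'\|_{X_\dl},
\]
which proves \eqref{lip}.
\end{proof}

\subsection{Construction of the flow}\label{SUB:flow}

From now on $N\ge4$ is a power of $2$, and
\[
\ld=\ld_N=(\log N)^{-2/5}.
\]
This choice ensures both $\ld^{-2}=o(\log N)$ and $\ld^{3/2}\sqrt{\log N}\to0$. A sequence $(u^N)$ of smooth solutions is \emph{admissible for} $u_0\in M_\dl$ if
\begin{itemize}
\item[(A1)] $\|u^N(0)-u_0\|_{M_\dl}=O(N^{-\eps})$ for some $\eps>0$;
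\item[(A2)] $\sup_{|t|\le T}\|S_{\ld_N}u^N(t)\|_M\to0$ for every $T$.
\end{itemize}
Let $\Sigma$ be the set of all $u_0$ that have an admissible sequence.

\begin{proof}[Proof of Theorem \ref{THM:flow}\,\textup{(a)} and \textup{(d)}]
Suppose that two smooth solutions satisfy $\|S_\ld u(t)\|_M,\|S_\ld u'(t)\|_M\le c_0$ for $|t|\le T$. We rescale and apply \eqref{lip} on consecutive unit intervals. This gives
\begin{equation}\label{stab}
\begin{aligned}
\sup_{|t|\le T}\|u(t)-u'(t)\|_{M_\dl}&\lesssim\ld^{-C}C^{T\ld^{-2}}\|u(0)-u'(0)\|_{M_\dl}\\
&=N^{o(1)}\|u(0)-u'(0)\|_{M_\dl}.
\end{aligned}
\end{equation}
Since $\ld_{2N}/\ld_N\to1$, this applies to consecutive terms of an admissible sequence. So the sequence has a limit $u\in C(\R;M_\dl)$, and
\begin{equation}\label{rate}
\sup_{|t|\le T}\|u^N(t)-u(t)\|_{M_\dl}=O(N^{-\eps/2}).
\end{equation}
By \eqref{stab} again, two admissible sequences for $u_0$ have the same limit. We define $\Phi_tu_0=u(t)$.

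By \eqref{rate}, $u^N(s+\cdot)$ is admissible for $\Phi_su_0$. Hence $\Phi_s\Sigma\subset\Sigma$ and $\Phi_t\Phi_s=\Phi_{t+s}$. The norm $\|S_\ld\,\cdot\,\|_M$ is invariant under $\tau_y$, $\Gamma_q$, and $\rho_\vartheta$. So translations, phase rotations, and \eqref{gal} map admissible sequences to admissible sequences. This proves (d).

It remains to verify the equation. Given $K$ large, choose $N\sim K^{8/\eps}$. On compact sets we have $|\theta_Kf|\lesssim K^{3/2}\|f\|_{M_\dl}$, by \eqref{inv}. Hence \eqref{rate} gives
\[
B(\theta_Ku,\theta_Ku)-B(\theta_Ku^N,\theta_Ku^N)=O(K^{-1})
\]
locally uniformly. Next, rescale $u^N$ by $\ld$, which turns $\theta_K$ into $\theta_{\ld K}$. On each time step, let $v$ be the fixed point given by Lemma \ref{LEM:local}. By \eqref{bil} and \eqref{tail},
\[
\|\I(\theta_{\ld K}v,\theta_{\ld K}v)-\I(v,v)\|_{X_\dl}\lesssim(\ld K)^{-\dl}.
\]
We apply $\dt-L$, pair with a test function, and sum over the steps by a partition of unity. This costs only a power of $\ld^{-1}$, that is, of $\log K$. Therefore $B(\theta_Ku^N,\theta_Ku^N)-B(u^N,u^N)\to0$ in $\mathcal D'(\R^2)$. Finally, $B(u^N,u^N)=(\dt-L)u^N\to(\dt-L)u$.
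\end{proof}

\subsection{White noise data}

The law of $\theta_N\xi^N$ is not invariant under \eqref{NLS}. We compare $u^N$ with an auxiliary flow for which it is.

\begin{proof}[Proof of Theorem \ref{THM:flow}\,\textup{(b)} and \textup{(c)}]
We show that $(u^N)$ is almost surely admissible for $\xi$. This also shows that $\Sigma$ has full measure and that $\Phi_t$ is $\mu$-measurable.

\smallskip\noindent\emph{Step 1: the data.}
The variance of $V_a(\theta_N\xi^N-\xi)(z)$ is bounded uniformly in $z$ and $N$. It is $O(N^{-2})$ for $|z|\le cN$, because there $g_z^a$ is concentrated well inside $[-N/2,N/2]$, and in frequency well inside the set where the multiplier $\theta_N$ equals $1$. Lemma \ref{LEM:gauss} with $r=4/\dl$ gives $\E\|\theta_N\xi^N-\xi\|_{M_\dl}^r\lesssim N^{-2}$. By the Borel--Cantelli lemma, (A1) holds almost surely with $\eps=\dl/4$.

\smallskip\noindent\emph{Step 2: an invariant approximation.}
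Choose a cutoff $\chi$ with $\chi\theta=\theta$, supported in $[-C_1,C_1]$. Consider the $N$-periodic fields whose $a$th component has frequencies in $[-C_1m_aN,C_1m_aN]$. On this finite-dimensional space, let
\begin{equation}\label{aux}
\dt w=Lw+B_N(w,w)
\end{equation}
be the Hamiltonian equation obtained by replacing $\mathcal P$ with
\[
\operatorname{Re}\sum\gamma_{abc}\,(\chi_Nw)_a(\chi_Nw)_b\overline{(\theta_Nw)_c}.
\]
The Hamiltonian is invariant under $\rho_\vartheta$, so the mass over one period is conserved. By Liouville's theorem, \eqref{aux} preserves the Gaussian measure with density $e^{-\mathcal M}$. Let $w(0)$ be the orthogonal projection of $\xi^N$ onto this space. Then the law of $w(t)$ does not depend on $t$, and $\theta_Nw(0)=u^N(0)$.

The variance of $V_aS_\ld w(0)(z)$ is a constant multiple of
\[
\frac{\ld^4}{N}\sum_{k\in\frac{2\pi}N\Z,\ |k|\le C_1m_aN}|\widehat g(\ld k-m_ap)|^2 .
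\]
This is $O(\ld^3)$, with additional Gaussian decay for $|p|\ge2C_1N$. Apply Lemma \ref{LEM:gauss} with $\ell=N/\ld$ and $r=\log N$. By Chebyshev's inequality, for each $t$ we have
\begin{equation}\label{small}
\|S_\ld w(t)\|_M\le C\ld^{3/2}\sqrt{\log N}=C(\log N)^{-1/10}
\end{equation}
outside an event of probability $N^{-2}$. Almost surely, then, for every $T$ and all large $N$, \eqref{small} holds at all times $t\in\ld^2\Z$ with $|t|\le T+1$.

\smallskip\noindent\emph{Step 3: comparison.}
We rescale by $\ld$ and keep the notation $w$, $u^N$. The multipliers become $\theta_{N'}$ and $\chi_{N'}$ with $N'=\ld N$. Consider one unit time step, starting at an integer time that we call $0$.

Let $\I_N$ be defined as $\I$, with $B_N$ in place of $B$. Each monomial of $B_N$ is a monomial of $B$ carrying one multiplier on each input and one on the output. Two of these are $\chi_{N'}$ and one is $\theta_{N'}$. So $\I_N$ obeys \eqref{bil}, and \eqref{fix} holds for $w$ with $\I_N$ in place of $\I$. By \eqref{small}, $\|w\|_{X_0}\lesssim(\log N)^{-1/10}$. Since $\chi^2\theta=\theta$, repeated use of \eqref{comm} shows that both
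\[
\theta_{N'}\I_N(w,w)\qquad\text{and}\qquad\I(\theta_{N'}w,\theta_{N'}w)
\]
differ from $\theta_{N'}^2\I(w,w)$ by $O(N'^{-1/20})$ in $X_0$. Thus $v=\theta_{N'}w$ satisfies \eqref{fix} up to an error of this size. If $\|u^N(0)-v(0)\|_M\le c_0/2$, then Lemma \ref{LEM:local} applies to $u^N$, and \eqref{bil} yields
\[
\sup_{|t|\le1}\|u^N(t)-v(t)\|_M\le C\big(\|u^N(0)-v(0)\|_M+N'^{-1/20}\big).
\]
The difference vanishes initially, and there are $O(T\ld^{-2})=o(\log N)$ steps. By induction we obtain, in the original variables,
\begin{equation}\label{close}
\sup_{|t|\le T}\big\|S_\ld\big(u^N(t)-\theta_Nw(t)\big)\big\|_M\le N^{-\frac1{20}+o(1)}.
\end{equation}
Together with the bound on $\|w\|_{X_0}$, this proves (A2), and hence (b).

By (b) and \eqref{close}, $\theta_Nw(t)\to\Phi_t\xi$ almost surely. But $\theta_Nw(t)$ has the law of $\theta_N\xi^N$, which converges to $\xi$ by Step 1. This proves (c).
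\end{proof}

\section{Mixing of white noise}\label{SEC:mix}

\subsection{Spectrum and decay of correlations}

In this section $\E$ denotes integration against $\mu$, and $\jb{F,G}=\E[F\overline G]$. Define
\[
U_tF=F\circ\Phi_t,\qquad W_yF=F\circ\tau_y,\qquad C_qF=F\circ\Gamma_q .
\]
These are strongly continuous unitary groups, and they respect products. Write $U_t=e^{itH}$, $W_y=e^{iyP}$, and $C_q=e^{iqK}$.

We say that $F$ has \emph{charge} $m$ if $F\circ\rho_\vartheta=e^{im\vartheta}F$ for all $\vartheta$. Every monomial has a charge. So $L^2(\mu)$ is the orthogonal sum of the spaces of fixed charge, and the three groups preserve these spaces. We have $\tau_y\Gamma_q=\rho_{-qy}\Gamma_q\tau_y$. Together with Theorem \ref{THM:flow}\,(d), this gives, in charge $m$,
\begin{equation}\label{rel}
U_tW_y=W_yU_t,\quad C_qU_t=e^{-imq^2t/2}U_tW_{qt}C_q,\quad C_qW_y=e^{-imqy}W_yC_q .
\end{equation}

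If $F$ is a polynomial of mean zero, then $\jb{W_yF,F}=0$ for large $|y|$, by independence. Hence the spectral measure of $F$ for $P$ has a bounded density. By density of the polynomials, the kernel of $P$ consists of the constants.

\begin{proof}[Proof of Theorem \ref{THM:mix}\,\textup{(a)}]
Let $F$ have mean zero and charge $m$, and let $\nu$ be its joint spectral measure for $(H,P)$. If $E\subset\R$ is a Lebesgue null set, then \eqref{rel} gives
\[
\int_\R\|\mathbf 1_E(H)C_{-q}F\|^2\,dq=\iint\mathbf 1_E\big(h+qk-\tfrac12mq^2\big)\,dq\,d\nu(h,k)=0 .
\]
Indeed, $k\ne0$ for $\nu$-almost every $(h,k)$, and a nonconstant polynomial in $q$ pulls null sets back to null sets. The integrand on the left is continuous in $q$, so $\mathbf 1_E(H)F=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:mix}\,\textup{(b)}]
It suffices to estimate $\jb{U_tF,G}$ for $|t|\ge1$, where $F$ and $G$ are polynomials of mean zero and the same charge $m$. They belong to the domain of $K$. Since their spectral densities for $P$ are bounded, every bounded integrable function $b$ satisfies
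\begin{equation}\label{L1}
|\jb{U_tb(P)F,G}|\le\big\||b|^{1/2}(P)F\big\|\,\big\||b|^{1/2}(P)G\big\|\lesssim\|b\|_{L^1(\R)}.
\end{equation}
Let $\theta$ be a cutoff and $\kappa>0$. Put $\zeta(k)=(1-\theta(k/\kappa))/k$ and $F'=\zeta(P)F$. By \eqref{rel}, $C_qF'=\zeta(P-mq)C_qF$. So $F'$ lies in the domains of $P$ and $K$, and
\[
KF'=\zeta(P)KF+im\,\zeta'(P)F .
\]
Apply the second identity in \eqref{rel} to $F'$, pair with $G$, and differentiate at $q=0$. We get
\[
t\,\jb{U_tPF',G}=\jb{U_tF',KG}-\jb{U_tKF',G}.
\]
The right-hand side is $O(\kappa^{-1})$, by \eqref{L1} and the bound $\|\zeta\|_{L^\infty}+\|\zeta'\|_{L^1}\lesssim\kappa^{-1}$. Since $F=PF'+\theta(P/\kappa)F$, another use of \eqref{L1} gives
\[
|\jb{U_tF,G}|\lesssim(\kappa|t|)^{-1}+\kappa .
\]
Take $\kappa=|t|^{-1/2}$.
\end{proof}

\subsection{Mixing of all orders}

We combine \eqref{rel} with the repeated use of the Cauchy--Schwarz inequality familiar from \cite{Gow}.

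\begin{proof}[Proof of Theorem \ref{THM:mix}\,\textup{(c)}]
By density in $L^{n+1}(\mu)$, we may assume that each $F_i$ is a polynomial with a charge. Order the times as $t_0<\dots<t_n$. By induction on $n$, we may also assume that $\E F_n=0$. We must show that $I=\E\prod_iU_{t_i}F_i$ tends to $0$.

Apply $C_q$ inside the expectation. By \eqref{rel}, H\"older's inequality, and the bound $\|C_qF_i-F_i\|_{L^{n+1}}\lesssim|q|$, we have
\[
I=c(q)\,\E\prod_{i=0}^nW_{qt_i}U_{t_i}F_i+O(|q|),\qquad|c(q)|=1,
\]
uniformly in the times. Take $q=q_0+\dots+q_{n-1}$, with $\mathbf q=(q_j)$ uniformly distributed in $[0,\eps]^n$, and translate all factors by $-\sum_jq_jt_j$. Then
\[
I=\E_{\mathbf q}\Big[c(q)\,\E\prod_{i=0}^nW_{y_i(\mathbf q)}U_{t_i}F_i\Big]+O(\eps),\qquad y_i(\mathbf q)=\sum_{j=0}^{n-1}q_j(t_i-t_j).
\]
For $i<n$, the $i$th factor does not depend on $q_i$. We apply the Cauchy--Schwarz inequality $n$ times. At step $i$ we duplicate the variable $q_i$ and discard all copies of the $i$th factor, whose moments are bounded uniformly. After removing $U_{t_n}$ by invariance, we obtain
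\[
|I|\lesssim\eps+\bigg(\E_{\mathbf q^0,\mathbf q^1}\Big|\E\prod_{e\in\{0,1\}^n}W_{y_n(\mathbf q^e)}F_n^{(e)}\Big|\bigg)^{2^{-n}}.
\]
Here $\mathbf q^0,\mathbf q^1$ are independent copies of $\mathbf q$, $\mathbf q^e=(q_j^{e_j})_j$, and $F_n^{(e)}$ is $F_n$ or its conjugate.

The inner expectation is bounded. Since $F_n$ has mean zero and depends only on the noise in a bounded interval, it vanishes unless $|y_n(\mathbf q^e)-y_n(\mathbf q^0)|\le C$ for some $e\ne0$. This event has probability $O\big(\eps^{-1}(t_n-t_{n-1})^{-1}\big)$. Hence $\limsup|I|\lesssim\eps$, and $\eps$ is arbitrary.
\end{proof}

\section{Mixing of Gibbs measures}

\subsection{The one-dimensional gas}

Let $\phi\in C^2(\R)$ be an even, compactly supported, superstable pair potential. For instance, $\phi$ is superstable if $\phi\ge0$ and $\phi(0)>0$. Consider Newton's equations
\begin{equation}\label{newton}
\dot x_i=v_i,\qquad\dot v_i=-\sum_{j\ne i}\phi'(x_i-x_j)
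\end{equation}
for a locally finite configuration $\omega=\{(x_i,v_i)\}$ on the line. Fix any inverse temperature $\beta>0$ and any activity. Let $\nu$ be a tempered Gibbs measure that is invariant and ergodic under the translations $\tau_y$; such a measure exists \cite{Ru}. We use only the following known facts.
\begin{itemize}
\item[(G1)] The $n$-point correlation functions of the positions are bounded by $C^n$; see \cite{Ru}. Hence the number of particles in a bounded interval has all exponential moments.
\item[(G2)] Given the positions, the velocities are independent centered Gaussians of variance $\beta^{-1}$.
\item[(G3)] There is a $\nu$-preserving flow $\Psi_t$, defined almost everywhere, whose orbits solve \eqref{newton}. Along each orbit, only finitely many particles visit a bounded interval in bounded time. See \cite{La68,La75,MPP}.
\end{itemize}

\begin{theorem}\label{THM:gas}
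The flow $\Psi_t$ is mixing. That is, for all $F,G\in L^2(\nu)$,
\[
\lim_{|T|\to\infty}\int(F\circ\Psi_T)\,G\,d\nu=\int F\,d\nu\int G\,d\nu .
\]
\end{theorem}

\begin{remark}\label{REM:limits}
The proof needs that, up to time $T$, the origin is influenced only by a region of length $o(T^2)$. We have no such bound for NLS with Gibbs data, where high frequencies travel arbitrarily fast. Also, the mechanism is kinematic. It works equally for integrable and non-integrable interactions, and it does not classify invariant measures or give ergodicity in finite volume.
\end{remark}

\subsection{An approximate light cone}

Propagation bounds with logarithmic corrections go back to \cite{MPPT}. We prove the version we need. For large $T$, put
\[
R=T\log^2T,\qquad\Lambda=4\log T .
\]
Call a solution of \eqref{newton} \emph{tame} if, for $0\le t\le T$, every particle in $[-3R,3R]$ has speed at most $\Lambda$, and every unit subinterval of $[-3R,3R]$ contains at most $\Lambda$ particles.

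\begin{lemma}\label{LEM:tame}
With probability tending to $1$ as $T\to\infty$, the orbit $(x_i(t),v_i(t))$ of $\omega$ is tame, and so are all its boosts $(x_i(t)+qt,v_i(t)+q)$ with $|q|\le1$.
\end{lemma}

\begin{proof}
Let $\chi\in C_c^\infty(\R)$ be nonnegative with $\chi=1$ on $[-1,1]$, and set $Y_k(\omega)=\sum_i\chi(x_i-k)\jb{v_i}$ for $k\in\Z$. This bounds both the number and the speeds of the particles in $[k-1,k+1]$. Let $\dot Y_k$ be its derivative along \eqref{newton}. By (G1) and (G2), both $e^{Y_k}$ and $\dot Y_k$ belong to $L^2(\nu)$, uniformly in $k$. By (G3),
\[
\int\sup_{0\le t\le T}e^{Y_k(\Psi_t\omega)}\,d\nu\le\int e^{Y_k}\,d\nu+T\int|\dot Y_k|e^{Y_k}\,d\nu\lesssim T .
\]
So, outside an event of probability $O(RT^{-2})$, we have $Y_k(\Psi_t\omega)\le3\log T$ for all $|k|\le4R$ and $0\le t\le T$. This implies the claim.
\end{proof}

\begin{lemma}\label{LEM:cone}
Let $(x_i,v_i)$ and $(x_i',v_i')$ be tame solutions with $x_i(0)=x_i'(0)$ for all $i$, and with $v_i(0)=v_i'(0)$ whenever $|x_i(0)|\le R$. If $T$ is large, then
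\[
|x_i(T)-x_i'(T)|+|v_i(T)-v_i'(T)|\le e^{-T/2}
\]
for every $i$ with $\min(|x_i(T)|,|x_i'(T)|)\le R/4$.
\end{lemma}

\begin{proof}
For $r\le R$ and $0\le t\le T$, define
\begin{gather*}
J(r,t)=\{i:\min(|x_i(t)|,|x_i'(t)|)\le r-\Lambda t\},\\
d(r,t)=\max_{i\in J(r,t)}|x_i(t)-x_i'(t)|,
\end{gather*}
with $\max\emptyset=0$. By the speed bound, $J(r,t)\subset J(r,s)$ for $s\le t$. In particular, a particle in $J(r,t)$ has the same initial data in both solutions. Since $\Lambda T\le R/4$, both its trajectories stay in $[-2R,2R]$, and $d(r,t)\le2\Lambda T$.

Choose $r_0$ with $\operatorname{supp}\phi\subset[-r_0+1,r_0-1]$. We claim that
\begin{equation}\label{force}
|\dot v_i(s)-\dot v_i'(s)|\le C\Lambda\,d(r+r_0,s)\qquad\text{for }i\in J(r,s),\ r+r_0\le R .
\end{equation}
If $|x_i(s)-x_i'(s)|\le1$, then at most $C\Lambda$ particles interact with $i$ in either solution, and they all belong to $J(r+r_0,s)$. So \eqref{force} follows from the boundedness of $\phi''$. Otherwise $d(r+r_0,s)>1$, and \eqref{force} holds because both forces are $O(\Lambda)$.

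Integrating twice gives
\[
d(r,t)\le C\Lambda\int_0^t(t-s)\,d(r+r_0,s)\,ds .
\]
We iterate this $n=\lfloor R/(4r_0)\rfloor$ times. Since $n\sim T\log^2T$, we get
\[
d(3R/4,t)\le2\Lambda T\,\frac{(C\Lambda T^2)^n}{(2n)!}\le e^{-T}\qquad(0\le t\le T).
\]
The indices in the statement belong to $J(R/2,T)$. One integration of \eqref{force} now bounds their velocities as well.
\end{proof}

\subsection{Local boosts}

\begin{proof}[Proof of Theorem \ref{THM:gas}]
By exchanging $F$ and $G$, it suffices to let $T\to+\infty$. By density, we may assume that $F$ and $G$ are bounded Lipschitz functions of finitely many sums $\sum_ih(x_i,v_i)$ with $h\in C_c^\infty(\R^2)$. Write $\E$ for integration against $\nu$.

Let $b_q$ add $q$ to every velocity, and let $b_q^R$ add $q$ only to the velocities of the particles in $[-R,R]$. Fix $\eps\in(0,1)$ and suppose that
\[
0\le q\le\eps R^{-1/2}.
\]
All error terms below are uniform in such $q$.

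Condition on the positions, and let $n$ be the number of particles in $[-R,R]$. By (G2), $b_q^R$ shifts a Gaussian vector by $q\sqrt{\beta n}$ standard deviations. Since $\E n\lesssim R$, the law of $b_q^R\omega$ is absolutely continuous with respect to $\nu$, at total variation distance $O(q\sqrt R)=O(\eps)$. Hence
\begin{equation}\label{TV}
\E\big[F(\Psi_T\omega)G(\omega)\big]=\E\big[F(\Psi_Tb_q^R\omega)G(b_q^R\omega)\big]+O(\eps).
\end{equation}

We compare the orbit of $b_q^R\omega$ with the boosted orbit $b_q\tau_{qt}\Psi_t\omega$. Both solve \eqref{newton}, and their initial data are related as in Lemma \ref{LEM:cone}. By Lemma \ref{LEM:tame} and the total variation bound, both are tame with probability $1-O(\eps)-o(1)$. On this event, Lemma \ref{LEM:cone} gives
\[
F(\Psi_Tb_q^R\omega)=F(b_q\tau_{qT}\Psi_T\omega)+O(\Lambda e^{-T/2}).
\]
Next, $\E|F\circ b_q-F|\lesssim q$ and $\E|G\circ b_q^R-G|\lesssim q$, and $\tau_{qT}\Psi_T\omega$ has law $\nu$. So \eqref{TV} becomes
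\[
\E\big[F(\Psi_T\omega)G(\omega)\big]=\E\big[F(\tau_{qT}\Psi_T\omega)G(\omega)\big]+O(\eps)+o(1).
\]
Now average over $q$. The displacement $qT$ ranges over $[0,\ell]$, where $\ell=\eps\sqrt T/\log T$. Using once more that $\Psi_T$ preserves $\nu$, we obtain
\[
\big|\E[(F\circ\Psi_T)G]-\E F\,\E G\big|\le\|G\|_{L^\infty}\,\E\Big|\frac1\ell\int_0^\ell F\circ\tau_y\,dy-\E F\Big|+O(\eps)+o(1).
\]
As $T\to\infty$ we have $\ell\to\infty$, so the first term tends to $0$ by the mean ergodic theorem for translations. Since $\eps$ is arbitrary, the proof is complete.
\end{proof}

\appendix

\section{The bilinear estimate}\label{APP}

We prove Proposition \ref{PROP:bil}, beginning with two facts about the operators $Q_n$.

\begin{lemma}\label{LEM:osc}
\textup{(a)} If $\Lambda\ge1$ and $\|h^{(k)}\|_{L^\infty}\le\Lambda^k$ for $0\le k\le4$, then
\[
\|Q_n(e^{i\omega t}h)\|_{L^\infty}\lesssim\Big\langle\frac{\omega_n-\omega}{\Lambda+\jb{n}}\Big\rangle^{-4}.
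\]
\textup{(b)} We have $\big\|\eta(t)\int_0^tF(t',z)\,dt'\big\|_{\frac34,\dl}\lesssim\|F\|_{-\frac54,\dl}$.
\end{lemma}

\begin{proof}
(a) The $Q_n$ are uniformly bounded on $L^\infty$, so we may assume $|\omega_n-\omega|\gg\jb{n}$. Then the multiplier $\psi_n(\cdot)(\cdot-\omega)^{-4}$ has a kernel of $L^1$ norm $O(|\omega_n-\omega|^{-4})$. Apply it to $e^{i\omega t}h^{(4)}$.

(b) We argue for fixed $z$, with bounds uniform in $z$. Suppose that $h$ has spectrum in $\operatorname{supp}\psi_n$. By Bernstein's inequality, (a) applies to a multiple of $e^{-i\omega_nt}\eta h$ with $\Lambda\sim\jb{n}$. Since $|\omega_{n'}-\omega_n|\gtrsim|n'-n|(\jb{n}+\jb{n'})$, we get
\[
\|Q_{n'}(\eta h)\|_{L^\infty}\lesssim\jb{n'-n}^{-4}\|h\|_{L^\infty}.
\]
For $|n|\ge2$, the function $Q_nF$ has a primitive $h$ with the same spectrum and $\|h\|_{L^\infty}\lesssim\jb{n}^{-2}\|Q_nF\|_{L^\infty}$, and $\eta\int_0^tQ_nF=\eta h-\eta h(0)$. For $|n|\le1$, the first four derivatives of $\eta\int_0^tQ_nF$ are $O(\|Q_nF\|_{L^\infty})$, and (a) applies with $\omega=0$. Summing over $n'$ and $n$ proves (b).
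\end{proof}

Fix a monomial $u_bv_c$ in the $a$th component of $B$, so that $m_b+m_c=m_a$. Let $L_b$ be the $b$th entry of $L$, with $L_{-b}=\overline{L_b}$, and put $g_b(t)=e^{tL_b}g$. By Galilean invariance,
\begin{equation}\label{packet}
e^{tL_b}g_z^b(y)=e^{im_b(p(y-x)-p^2t/2)}g_b(t,y-x-pt).
\end{equation}
Let $F=V_b(e^{-tL}u)$ and $G=V_c(e^{-tL}v)$. By \eqref{inv}, the transform $V_a$ of $\eta e^{-tL_a}(u_bv_c)$ is a constant multiple of $\mathcal B_1(F,G)$, where
\begin{gather*}
\mathcal B_\sigma(F,G)(t,z)=\eta(t)\iint\sigma(z,z_1,z_2)\,\mathcal K(t,z,z_1,z_2)\,F(t,z_1)G(t,z_2)\,dz_1dz_2,\\
\mathcal K=\int e^{tL_b}g^b_{z_1}\cdot e^{tL_c}g^c_{z_2}\cdot\overline{e^{tL_a}g^a_z}\,dy .
\end{gather*}
We first assume that $F$ and $G$ decay rapidly in the velocity, so that all integrals converge absolutely.

\begin{lemma}\label{LEM:bil}
If $|\sigma|\le\jb{z-z_1}^{\frac1{10}}\jb{z-z_2}^{\frac1{10}}$, then
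\[
\|\mathcal B_\sigma(F,G)\|_{-\frac54,0}\lesssim\|F\|_{\frac34,0}\|G\|_{\frac34,0}.
\]
\end{lemma}

\begin{proof}
Fix $z=(x,p)$, and write $z_j=z+(x_j,p_j)$ and $\kappa=m_bp_1+m_cp_2$. Insert \eqref{packet} and shift $y$ by $x+pt$. Because $m_b+m_c=m_a$, we find
\[
\mathcal K=e^{i\vartheta}e^{-it\Omega}\,\Theta(t,\kappa,x_1+p_1t,x_2+p_2t),\qquad\Omega=\tfrac12(m_bp_1^2+m_cp_2^2),
\]
where $\vartheta$ is real and independent of $t$, and
\[
\Theta(t,\kappa,y_1,y_2)=\int e^{i\kappa y}g_b(t,y-y_1)g_c(t,y-y_2)\overline{g_a(t,y)}\,dy .
\]
For $|t|\le2$, the function $\Theta$ and its time derivatives are bounded in the Schwartz space in $(\kappa,y_1,y_2)$. Moreover,
\[
|\Omega-\gamma p_1^2|\lesssim\jb{\kappa}^2\jb{p_1},\qquad\gamma=\frac{m_am_b}{2m_c}\ne0,
\]
and $\jb{z-z_j}\lesssim\jb{x_j+p_jt}\jb{p_1}\jb{\kappa}$ for $|t|\le2$.

Consider the contribution of $Q_{n_1}F$ and $Q_{n_2}G$, normalized to have supremum at most $1$. Put $n_*=\jb{n_1}+\jb{n_2}$. By Bernstein's inequality, each time derivative of $e^{-i\omega_{n_1}t}Q_{n_1}F$ or $e^{-i\omega_{n_2}t}Q_{n_2}G$ costs $O(n_*)$. For fixed $(p_1,\kappa)$, the integral over $(x_1,x_2)$ therefore has the form
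\[
e^{i(\omega_{n_1}+\omega_{n_2}-\gamma p_1^2)t}h(t),\qquad\|h^{(k)}\|_{L^\infty}\lesssim\jb{\kappa}^{-2}\jb{p_1}^{\frac15}(\jb{p_1}+n_*)^k\quad(k\le4).
\]
Apply Lemma \ref{LEM:osc}\,(a) and integrate in $\kappa$. With $\varpi=\omega_n-\omega_{n_1}-\omega_{n_2}$, we obtain
\[
\sup_{t,z}|Q_n\mathcal B_\sigma(Q_{n_1}F,Q_{n_2}G)|\lesssim\mathcal J:=\int_\R\jb{p_1}^{\frac15}\Big\langle\frac{\varpi+\gamma p_1^2}{\jb{p_1}+n_*+\jb{n}}\Big\rangle^{-4}dp_1 .
\]

Suppose that $|n|\le4n_*$, so that $|\varpi|\lesssim n_*^2$. For $|p_1|\gg n_*$, the integrand is $O(\jb{p_1}^{-3})$. The remaining region contributes at most
\[
Cn_*^{1/5}\int_\R\Big\langle\frac{\varpi+\gamma p_1^2}{n_*}\Big\rangle^{-4}dp_1\lesssim n_*^{\frac15+\frac12}.
\]
Suppose instead that $|n|>4n_*$, so that $|\varpi|\sim n^2$. In the region $|p_1|\sim|n|$, the substitution $s=\gamma p_1^2/|n|$ has a bounded Jacobian and gives $O(|n|^{1/5})$. Elsewhere the integrand is again $O(\jb{p_1}^{-3})$.

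In both cases $\mathcal J\lesssim n_*^{7/10}+\jb{n}^{1/5}$. Hence
\[
\sum_n\jb{n}^{-5/4}\mathcal J\lesssim n_*^{7/10}\lesssim\jb{n_1}^{3/4}\jb{n_2}^{3/4},
\]
and the lemma follows by summing over $n_1$ and $n_2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PROP:bil}]
Take $\sigma=\jb{z}^{-\dl_1-\dl_2}\jb{z_1}^{\dl_1}\jb{z_2}^{\dl_2}$. Lemmas \ref{LEM:bil} and \ref{LEM:osc}\,(b) then prove \eqref{bil} for frequency localized $u$ and $v$, even for $\dl_j\le\frac1{10}$. In general, \eqref{tail} shows that $\theta_Nu\to u$ and $\theta_Nv\to v$ after a slight increase of $\dl_1$ and $\dl_2$. So $\I(\theta_Nu,\theta_Nv)$ converges, the limit does not depend on $\theta$, and \eqref{bil} follows from Fatou's lemma.

For \eqref{comm}, we may by \eqref{mult} replace $\theta_N$ with multiplication by $\theta(p/N)$ on the phase plane, at a cost $O(N^{-1})$. What remains is $\mathcal B_\sigma$, where $\sigma$ is the difference between the values of this function at $z_1$ and at $z$. Since $|\sigma|\lesssim N^{-1/20}\jb{z-z_1}^{1/20}$, the same two lemmas complete the proof.
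\end{proof}

\end{document}
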